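\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\bz}{\mathbb Z}
\newcommand{\bc}{\mathbb C}
\newcommand{\br}{\mathbb R}
\newcommand{\bk}{\Bbbk}
\newcommand{\bi}{\mathbf i}
\newcommand{\bu}{\mathbf U}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\CG}{\mathfrak{Cg}}
\newcommand{\fl}[1]{\lfloor #1\rfloor}

\begin{document}

\title{Demazure flags for arbitrary Kac--Moody algebras}
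\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the tensor product of a Demazure module with a dominant character admits a Demazure flag. The result holds for every Kac--Moody algebra, symmetrizable or not, and over the integers. This solves a problem of Joseph. It follows that in every affine type a stable Demazure module of level $m'$ has a flag by stable Demazure modules of level $m$ for all $m\ge m'$, as was shown by Biswal, Chari and Kus in type $\mathtt A_2^{(2)}$. We also give a cancellation--free formula for the multiplicities. The proof moves the highest weight along a real line segment and follows the resulting line bundles on Bott--Samelson schemes.
\end{abstract}

\maketitle

\section*{Introduction}

The Demazure module $V_w(\mu)$ is the module for the Borel subalgebra generated by an extremal vector of weight $w\mu$ in an integrable module of highest weight $\mu$. Joseph asked in \cite{J85} whether $V_w(\mu)$, after twisting by a dominant character, has a filtration by Demazure modules. Such a filtration is called a Demazure flag, and its dual is called an excellent filtration. In finite type the answer is positive, by work of Polo \cite{P89} in many cases and of Mathieu \cite{M89b,M90} in general. Joseph \cite{J06} treated symmetric Kac--Moody algebras. His proof uses the corresponding statement for crystals \cite{J03,LLM02} together with a positivity property of the canonical basis, which restricts it to the symmetric case. The symmetrizable case is recorded as expected in the recent paper \cite{GRV26}.

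For affine Lie algebras the question is closely tied to change of level. Naoi \cite{N12} deduced from \cite{J06} that, in the untwisted simply--laced types, a stable Demazure module of level $m'$ has a flag by stable Demazure modules of any level $m\ge m'$. Constructive proofs were given for $\mathtt A_1^{(1)}$ in \cite{CSSW14} and for $\mathtt A_2^{(2)}$ by Biswal, Chari and Kus \cite[Theorem 1]{BCK}. Kato \cite{Ka22} proved the statement by homological methods for all twisted types other than $\mathtt A_{2n}^{(2)}$. To our knowledge it has remained open for $\mathtt A_{2n}^{(2)}$ with $n\ge2$, and for $\mathtt B_n^{(1)}$, $\mathtt C_n^{(1)}$, $\mathtt F_4^{(1)}$ and $\mathtt G_2^{(1)}$.

In this paper we answer Joseph's question with no hypothesis on the generalized Cartan matrix or on the characteristic. The theorem on change of level follows in all affine types. The proof also lists the sections of the flag, and so gives a formula for the graded multiplicities for every pair of levels.

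The idea is to let the highest weight be real. A real weight $x$ determines a real divisor on a Bott--Samelson scheme, and we consider the sections of its integer part. As $x$ moves along a generic segment, this module changes at finitely many points. Each change is either trivial or is a module of the same kind for a shorter Weyl group element. Meanwhile the twisting character moves along a broken line. When this line meets a wall of the dominant chamber, the module is obtained from a shorter one by a Demazure functor. An induction on length then produces the flag. Neither Frobenius splitting nor canonical bases enter the argument, so it also gives a new proof of Mathieu's theorem.

Several ingredients have antecedents. Rounded fractional divisors on Bott--Samelson varieties, and the recursions that they satisfy, occur in $K$--theory in the work of Koncki and Weber \cite{KW23}. Our broken lines are generic perturbations of Littelmann's paths \cite{L94}, in the spirit of the alcove model of Lenart and Postnikov \cite{LP08}. Path and crystal rules for the multiplicities, at the level of characters, go back to \cite{J03,LLM02}; see \cite{BK21} for another rule in type $\mathtt A_1^{(1)}$. Filtrations of line bundles on Schubert varieties by structure sheaves of smaller Schubert varieties were studied in \cite{LS03,M00}.

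Section~\ref{prelim} fixes notation and Section~\ref{main} states the results. The modules attached to real weights are introduced in Section~\ref{modules}, and their recursions are established in Section~\ref{recursions}. The theorems are proved in the last two sections.

\section{Preliminaries}\label{prelim}

\subsection{} The ground ring $\bk$ is either $\bz$ or a field. Tensor products and duals are taken over $\bk$. The reader who is interested only in complex Lie algebras may take $\bk=\bc$. We write $\fl a$ for the integer part of $a\in\br$, and apply this operation to real divisors coefficient by coefficient.

\subsection{} Let $A=(a_{ij})_{i,j\in I}$ be any generalized Cartan matrix. Let $\lie g=\lie n^-\oplus\lie h\oplus\lie n^+$ be the complex Kac--Moody algebra defined by the Chevalley--Serre relations, with generators $e_i,f_i$, and put $\lie b=\lie h\oplus\lie n^+$. Fix a weight lattice $P\subset\lie h^*$ and its dual $P^\vee\subset\lie h$. They contain the simple roots $\alpha_i\in P$, the simple coroots $h_i\in P^\vee$, and weights $\omega_i\in P$ with $\omega_i(h_j)=\delta_{ij}$. An element $x$ of $P_\br=P\otimes_\bz\br$ is \emph{dominant} if $x(h_i)\ge0$ for all $i$. Let $P^+$ be the set of dominant elements of $P$.

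Let $W$ be the Weyl group, with simple reflections $s_i$ and length function $\ell$. For $J\subset I$, let $W_J$ be the subgroup generated by the $s_j$ with $j\in J$. We write $s_i*u$ for the longer of $u$ and $s_iu$. A real root $\beta$ has a coroot $h_\beta$ and a reflection $s_\beta$. The coroots of distinct positive real roots are not proportional. An \emph{inversion} of $v\in W$ is a positive real root $\beta$ with $v\beta<0$, or equivalently with $\ell(vs_\beta)<\ell(v)$.

For a word $\bi=(i_1,\dots,i_n)$ in $I$, not necessarily reduced, set
$$w(\bi)=s_{i_1}\cdots s_{i_n},\qquad \beta_j=s_{i_n}\cdots s_{i_{j+1}}\alpha_{i_j}\quad(1\le j\le n).$$
If $\bi$ is reduced, the $\beta_j$ are distinct and are the inversions of $w(\bi)$. Let $\bi(j)$ be the word obtained by deleting the $j$th letter. Then $w(\bi(j))=w(\bi)s_{\beta_j}$, and the roots attached to $\bi(j)$ are
\begin{equation}\label{subword}
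s_{\beta_j}\beta_1,\ \dots,\ s_{\beta_j}\beta_{j-1},\ \beta_{j+1},\ \dots,\ \beta_n .
\end{equation}

\subsection{} We use the standard affine group schemes attached to these data. See \cite{M88,M89a} for the construction over $\bz$, and \cite[Chapters VI, VII]{Ku02} for the complex case. Let $\bu_\bz(\lie n^+)$ be the ring generated by the divided powers of the $e_i$. The Borel group $\cB$ is the semidirect product of the split torus $T$ with character group $P$ and a pro--unipotent group. A $\cB$--module of finite rank is a $P$--graded $\bk$--module with a compatible action of $\bu_\bz(\lie n^+)$. For $\bk=\bc$ it is a finite--dimensional weight module for $\lie b$ with weights in $P$. Let $\bk_\chi$ be the rank one module of weight $\chi\in P$.

If $W_J$ is finite, there is a parabolic group $\cP_J\supset\cB$. It is the semidirect product of a split reductive group with Weyl group $W_J$ and a pro--unipotent group, and $\cP_J/\cB$ is the flag scheme of this reductive group. We only need $|J|\le2$, and we write $\cP_i=\cP_{\{i\}}$. Fix lifts $\dot s_i\in\cP_i$ which satisfy the braid relations.

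For $\mu\in P^+$, let $L(\mu)$ be the $\lie g$--module generated by a vector of weight $\mu$ which is killed by all $e_i$ and $f_i^{\mu(h_i)+1}$. It is irreducible when $A$ is symmetrizable. For $w\in W$ choose a non--zero $v_{w\mu}\in L(\mu)$ of weight $w\mu$. The \emph{Demazure module} is the $\cB$--module
$$V_w(\mu)=\bk\otimes_\bz\bu_\bz(\lie n^+)v_{w\mu}.$$
It is free of finite rank and depends only on $w\mu$. Its character does not depend on $\bk$, and is the sum of $e^{w\mu}$ and terms of higher weight. Over $\bc$ we have $V_w(\mu)\subset V_{s_i*w}(\mu)$.

\subsection{}\label{functors} Since $\cP_i/\cB\cong\mathbb P^1$, a $\cB$--module $M$ gives $\cP_i$--modules
$$H_i^p(M)=H^p(\cP_i/\cB,\ \cP_i\times^\cB M),\qquad H_i=H_i^0,$$
which vanish for $p\ge2$. Short exact sequences give long exact sequences. Let $E$ be a $\cP_i$--module which is free of finite rank. The tensor identity and the cohomology of $\cO$ and $\cO(-1)$ on $\mathbb P^1$ give
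\begin{equation}\label{P1}
H_i(E)\cong E,\qquad H_i^1(E)=0,\qquad H_i^p(\bk_{-\chi}\otimes E)=0\ \text{ for all $p$ if }\chi(h_i)=-1 .
\end{equation}
The first isomorphism is evaluation at the base point. In particular, a $\cB$--homomorphism between two such modules is a $\cP_i$--homomorphism.

\subsection{}\label{BS} The Bott--Samelson scheme of $\bi=(i_1,\dots,i_n)$ is
$$Z_\bi=\cP_{i_1}\times^\cB\cdots\times^\cB\cP_{i_n}/\cB .$$
It is an iterated $\mathbb P^1$--bundle over $\operatorname{Spec}\bk$ with a left action of $\cB$. The condition that the $j$th coordinate lie in $\cB$ defines a $\cB$--stable prime divisor $Z^j\cong Z_{\bi(j)}$. These divisors have simple normal crossings, and the $Z^l$ with $l\ne j$ cut out on $Z^j$ the corresponding divisors of $Z_{\bi(j)}$.

For $\chi\in P$, let $\cL_\bi(\chi)$ be the equivariant line bundle associated with the module $\bk_{-\chi}$ for the last copy of $\cB$. Its restriction to $Z^j$ is $\cL_{\bi(j)}(\chi)$.

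If $\bi=(i,\bi')$, then $Z_\bi=\cP_i\times^\cB Z_{\bi'}$ is a locally trivial fibration over $\cP_i/\cB$. For an equivariant line bundle $\mathcal F$ on $Z_{\bi'}$, the Leray spectral sequence gives
\begin{equation}\label{leray}
H^p(Z_\bi,\cP_i\times^\cB\mathcal F)\cong H^p_i\big(H^0(Z_{\bi'},\mathcal F)\big).
\end{equation}
This always holds for $p=0$, and it holds for all $p$ if $\mathcal F$ has no higher cohomology.

Finally, we need the following theorem of Kumar and Mathieu (\cite{M88}, \cite[Chapter VIII]{Ku02}), which is valid for every $A$. If $\bk=\bc$, $\mu\in P^+$ and $\bi$ is a reduced word for $w$, then
\begin{equation}\label{KM}
H^0(Z_\bi,\cL_\bi(\mu))\cong V_w(\mu)^*\quad\text{as $\cB$--modules.}
\end{equation}

\section{The main results}\label{main}

\subsection{} A \emph{Demazure flag} of a $\cB$--module $V$ is a chain of submodules $0=V_0\subset\cdots\subset V_k=V$ whose sections $V_j/V_{j-1}$ are Demazure modules. The characters of distinct Demazure modules are linearly independent, so the multiplicity of each section does not depend on the flag.

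\begin{thm}\label{thm1}
Let $A$ be an arbitrary generalized Cartan matrix, and let $\bk$ be $\bz$ or a field. For all $\lambda,\mu\in P^+$ and $w\in W$, the module $\bk_\lambda\otimes V_w(\mu)$ admits a Demazure flag.
\end{thm}

\begin{rem}
The sections over $\bz$ are free, so the theorem holds over every commutative ring. Taking $\mu=0$ shows that $\lambda$ must be dominant. Nor can $\bk_\lambda$ be replaced by an arbitrary Demazure module: for such products, much weaker filtration properties already fail in type $\mathtt A$ \cite{H26}.
\end{rem}

\subsection{}\label{corsec} Part (i) of the next statement concerns the generalized Demazure modules of \cite{LLM02}. Part (ii) says that a Demazure module restricts to a module filtered by Demazure modules of any standard Levi subalgebra. It extends \cite[Corollary (cor.\ to the main theorem)]{Ka22}, which treats the underlying simple Lie algebra in the affine types considered there.

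\begin{cor}\mbox{}
\begin{enumerate}[(i)]
\item For any word $(i_1,\dots,i_n)$ and any $\lambda_0,\dots,\lambda_n\in P^+$, the dual of
$$\bk_{-\lambda_0}\otimes H_{i_1}\big(\bk_{-\lambda_1}\otimes H_{i_2}(\cdots\otimes H_{i_n}(\bk_{-\lambda_n})\cdots)\big)$$
admits a Demazure flag.
\item Let $J\subset I$, $\mu\in P^+$ and $w\in W$. There is a $W_J$--invariant $\lambda\in P^+$ such that $V_w(\mu)$ has a filtration with sections of the form $\bk_{-\lambda}\otimes V_u(\nu)$, where $u\in W_J$ and $\nu\in P^+$.
\end{enumerate}
\end{cor}

\subsection{}\label{chains} We now describe the sections in Theorem~\ref{thm1}. Given $w$ and $\mu$, choose $\xi\in P_\br$ such that
\begin{enumerate}[(a)]
\item $\xi(h)\notin\bz$ for every non--zero $h\in P^\vee$;
\item $|\xi(uh_i)|<1$ for all $i\in I$ and all $u\in W$ with $\ell(u)\le\ell(w)$;
\item $(w\xi)(h_i)<0$ for all $i\in I$.
\end{enumerate}
This is possible because (b) and (c) define a non--empty open set, while (a) removes countably many hyperplanes. Put
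$$x(t)=t\mu+\xi,\qquad 0\le t\le1 .$$

\begin{defn}
A \emph{chain} is a sequence $C=\big((v_k,t_k,\eta_k)\big)_{0\le k\le r}$ in $W\times(0,1]\times P$, with $r\ge0$ and $t_0>\cdots>t_r>t_{r+1}:=0$, which satisfies the following conditions.
\begin{enumerate}[(C1)]
\item For $1\le k\le r$ we have $v_k=v_{k-1}s_\beta$ for a positive real root $\beta$ with $x(t_k)(h_\beta)\in\bz$. Moreover,
$$\ell(v_k)=\ell(v_{k-1})-1,\qquad \eta_k-v_kx(t_k)=\eta_{k-1}-v_{k-1}x(t_k).$$
\item For $0\le k\le r$ and $t_{k+1}\le t\le t_k$, the weight $\eta_k-v_kx(t)$ is dominant.
\item We have $\xi(h_\beta)>0$ for every inversion $\beta$ of $v_r$.
\end{enumerate}
We say that $C$ \emph{starts at} $(v_0,t_0,\eta_0)$.
\end{defn}

The segments in (C2) form a continuous broken line in the dominant chamber. Go through $k=1,\dots,r$ in order, and record $i$ whenever $(\eta_k-v_kx(t_k))(h_i)=0$. By Lemma~\ref{generic} below, there is at most one such $i$ for each $k$. If $j_1,\dots,j_b$ is the resulting list of walls, set
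$$u(C)=s_{j_1}*(s_{j_2}*\cdots(s_{j_b}*1)\cdots),\qquad \nu(C)=\eta_r .$$

\begin{thm}\label{thm2}
Let $\lambda\in P^+$, and let $C$ run over the chains starting at $(w,1,\lambda+w\mu)$. Then $\nu(C)\in P^+$, and $\bk_\lambda\otimes V_w(\mu)$ has a Demazure flag with one section $V_{u(C)}(\nu(C))$ for each $C$.
\end{thm}

\subsection{}\label{affine} Let $\bk=\bc$ and let $\lie g$ be affine, with the vertices $I=\{0,\dots,n\}$ numbered as in \cite{K90}. Let $c$ be the canonical central element and $d$ the scaling element. Take $P^\vee$ to be spanned by $h_0,\dots,h_n,d$, and normalize $\omega_0(d)=0$. In every type $\omega_0(c)=1$. Let $\mathring{\lie g}$ be the simple Lie algebra attached to $\{1,\dots,n\}$, and let $w_\circ$ be the longest element of its Weyl group. The current algebra $\CG=\mathring{\lie g}+\lie n^+$ is graded by $d$. In type $\mathtt A_{2n}^{(2)}$ it is the hyperspecial current algebra.

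Let $\gamma$ be a dominant integral weight of $\mathring{\lie g}$, and let $m\ge1$ and $p$ be integers. Denote by $[\gamma,m,p]\in P$ the weight which agrees with $w_\circ\gamma$ on $h_1,\dots,h_n$ and takes the values $m$ on $c$ and $p$ on $d$. Having positive level, it equals $w\mu$ for some $\mu\in P^+$ and $w\in W$, and $V_w(\mu)$ is then a graded $\CG$--module. For $p=0$ this is the \emph{stable Demazure module} $D(m,\gamma)$ of level $m$. For general $p$ it is $\tau_p^*D(m,\gamma)$, the same module with its grades raised by $p$. In type $\mathtt A_2^{(2)}$ these are the modules of \cite{BCK}.

A \emph{level $m$ Demazure flag} is a filtration by graded $\CG$--submodules with sections of the form $\tau_p^*D(m,\gamma')$, $p\ge0$. The graded multiplicity $[V:D(m,\gamma')]_q$ counts each section $\tau^*_pD(m,\gamma')$ of $V$ with weight $q^p$.

\begin{thm}\label{thm3}
Let $\lie g$ be of any affine type and let $m,m'\ge1$.
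\begin{enumerate}[(i)]
\item If $m\ge m'$, then every $D(m',\gamma)$ admits a level $m$ Demazure flag. Writing $[\gamma,m',0]=w\mu$ with $\mu\in P^+$, we have
$$[D(m',\gamma):D(m,\gamma')]_q=\sum_{p\ge0}q^p\,\#\big\{C:\ u(C)\nu(C)=[\gamma',m,p]\big\},$$
where $C$ runs over the chains starting at $(w,1,[\gamma,m,0])$.
\item If $m<m'$, then $D(m',\gamma)$ admits a level $m$ Demazure flag for only finitely many $\gamma$.
\end{enumerate}
\end{thm}

\begin{ex}
In type $\mathtt A_2^{(2)}$, write a weight $\chi$ as $(\chi(h_0),\chi(h_1))$, so that $\alpha_0=(2,-1)$ and $\alpha_1=(-4,2)$. For $D(1,1)$ we have $w=s_1s_0$ and $\mu=(1,0)$. Take $m=2$ and $-w\xi=(a,b)$, with $a,b>0$ small and generic. The starting weight is $\eta_0=(4,-1)$. The broken line meets the wall of $h_1$ at $t_1=1-b$, where $v_1=s_0$ and $\eta_1=(0,1)$. The chain may stop here, which gives the section $D(2,1)$. It may also continue with $v_2=1$, $t_2=1-a-4b$ and $\eta_2=\eta_1+\alpha_0=(2,0)$, which gives $\tau_1^*D(2,0)$. Thus $[D(1,1):D(2,0)]_q=q$, in agreement with \cite{BCK}.
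\end{ex}

We do not address the expectation in \cite{BCK} that these multiplicities give hypergeometric series at all levels.

\section{The modules \texorpdfstring{$N_\bi(x)$}{N(x)}}\label{modules}

In this section we attach a $\cB$--module to a word and a real weight, and prove four properties of the construction.

\subsection{} For a word $\bi=(i_1,\dots,i_n)$ and $x\in P_\br$, set
$$\Delta_\bi(x)=\sum_{j=1}^n x(h_{\beta_j})\,Z^j,\qquad \cO_\bi(x)=\cO_{Z_\bi}\big(\fl{\Delta_\bi(x)}\big),\qquad N_\bi^p(x)=H^p(Z_\bi,\cO_\bi(x)).$$
We regard $\cO_\bi(x)$ as a subsheaf of the sheaf of rational functions, and this makes it $\cB$--equivariant. The module $N_\bi(x):=N^0_\bi(x)$ consists of $0$ and the rational functions $F$ with $\operatorname{div}F+\Delta_\bi(x)\ge0$. It is free of finite rank.

\subsection{}\label{integral} For integral weights we recover the usual line bundles.

\begin{lem}
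For $\chi\in P$ there is an equivariant isomorphism $\cO_\bi(\chi)\cong\bk_{w(\bi)\chi}\otimes\cL_\bi(\chi)$.
\end{lem}

\begin{proof}
Suppose that $W_J$ is finite, with longest element $w_J$. Define a unit $\phi_{J,\chi}$ on the open Bruhat cell of $\cP_J$ by
$$\phi_{J,\chi}(b\,\dot w_J\,b')=(w_J\chi)(b)\,\chi(b'),\qquad b,b'\in\cB .$$
For $J=\{i\}$, its pullback to $SL_2$ is, up to sign, the lower left matrix entry raised to the power $\chi(h_i)$. Hence its divisor on $\cP_i$ is $\chi(h_i)\,\cB$.

Put $\chi_j=s_{i_{j+1}}\cdots s_{i_n}\chi$ and
$$\sigma_{\bi,\chi}(g_1,\dots,g_n)=\prod_{j=1}^n\phi_{\{i_j\},\chi_j}(g_j).$$
Since $s_{i_{j+1}}\chi_{j+1}=\chi_j$, this function is invariant under $(g_j,g_{j+1})\mapsto(g_jb,b^{-1}g_{j+1})$. It is multiplied by $\chi(b)$ under $g_n\mapsto g_nb$, and by $(w(\bi)\chi)(b)$ under $g_1\mapsto bg_1$. So it is a rational section of $\cL_\bi(\chi)$ and a $\cB$--eigenvector of weight $-w(\bi)\chi$. Its divisor is $\sum_j\chi_j(h_{i_j})Z^j=\Delta_\bi(\chi)$. Multiplication by $\sigma_{\bi,\chi}$ gives the isomorphism.
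\end{proof}

\subsection{}\label{first} The first letter of a word contributes a twisted Demazure functor.

\begin{lem}
Let $\bi=(i,\bi')$, let $a=(w(\bi')x)(h_i)$, and choose $\chi\in P$ with $\chi(h_i)=\fl a$. Then
$$N^p_\bi(x)\cong\bk_{s_i\chi}\otimes H^p_i\big(\bk_{-\chi}\otimes N_{\bi'}(x)\big).$$
This always holds for $p=0$, and it holds for all $p$ if $\cO_{\bi'}(x)$ has no higher cohomology.
\end{lem}

\begin{proof}
We have $\fl{\Delta_\bi(x)}=\fl aZ^1+\cP_i\times^\cB\fl{\Delta_{\bi'}(x)}$. The bundle $\cO(\fl aZ^1)$ is the pullback from $\cP_i/\cB$ of $\cO_{(i)}(\chi)$, which is $\bk_{s_i\chi}\otimes\cL_{(i)}(\chi)$ by Lemma~\ref{integral}. Therefore
$$\cO_\bi(x)\cong\bk_{s_i\chi}\otimes\big(\cP_i\times^\cB(\bk_{-\chi}\otimes\cO_{\bi'}(x))\big),$$
and \eqref{leray} applies.
\end{proof}

\subsection{}\label{braid} The next lemma allows us to write $N_v(x)$ for $N_\bi(x)$ when $\bi$ is a reduced word for $v$.

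\begin{lem}
If $\bi$ and $\bi'$ are reduced words for the same element, then $N_\bi(x)\cong N_{\bi'}(x)$ as $\cB$--modules for all $x\in P_\br$.
\end{lem}

\begin{proof}
We may assume that the words differ by one braid move, in a pair of letters $J$. Let $Y$ be defined like $Z_\bi$, with the block of factors involved in the move replaced by the single factor $\cP_J$. Then $Y$ is smooth and proper over $\bk$. Multiplication gives proper equivariant morphisms
$$Z_\bi\xrightarrow{\ \psi\ }Y\xleftarrow{\ \psi'\ }Z_{\bi'} .$$
Both are isomorphisms over the locus where every coordinate lies in its open cell.

For $\chi\in P$, the bundles $\cL_\bi(\chi)$ and $\cL_{\bi'}(\chi)$ are pullbacks of the same bundle on $Y$. The product of the factors of $\sigma_{\bi,\chi}$ in the block is the pullback of $\phi_{J,\chi_j}$, where $j$ is the last position of the block. Indeed, the two functions transform in the same way under all copies of $\cB$, and they agree at the point given by the $\dot s_i$. The same is true for $\bi'$. Hence $\sigma_{\bi,\chi}$ and $\sigma_{\bi',\chi}$ are pullbacks of the same rational section on $Y$.

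The divisor $\Delta_Y(\chi)$ of this section is additive in $\chi$. Extending linearly, we get
$$\Delta_\bi(x)=\psi^*\Delta_Y(x),\qquad\Delta_{\bi'}(x)=\psi'^*\Delta_Y(x)\qquad(x\in P_\br).$$
A real divisor on $Y$ is effective if and only if its pullback under $\psi$ is effective, and likewise for $\psi'$. So both modules are identified with the space of rational functions $F$ on $Y$ such that $F=0$ or $\operatorname{div}F+\Delta_Y(x)\ge0$.
\end{proof}

\subsection{}\label{restrict} Finally, we restrict to a divisor whose coefficient is an integer.

\begin{lem}
Suppose that $x(h_{\beta_j})\in\bz$, and put $v=w(\bi)$ and $v'=vs_{\beta_j}$. Then $vx-v'x\in P$ and
$$\cO_\bi(x)|_{Z^j}\cong\bk_{vx-v'x}\otimes\cO_{\bi(j)}(x)$$
equivariantly. The coefficients of $\Delta_{\bi(j)}(x)$ are congruent modulo $\bz$ to the numbers $x(h_{\beta_l})$, $l\ne j$.
\end{lem}

\begin{proof}
The coroot $h_{\beta_j}$ is conjugate to a simple coroot, so there is $\chi\in P$ with $\chi(h_{\beta_j})=x(h_{\beta_j})$. Then $y=x-\chi$ is fixed by $s_{\beta_j}$. Hence $vx-v'x=v\chi-v'\chi$, and
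$$\cO_\bi(x)=\cO_\bi(\chi)\otimes\cO_\bi(y),\qquad\cO_{\bi(j)}(x)=\cO_{\bi(j)}(\chi)\otimes\cO_{\bi(j)}(y).$$
The divisor $\Delta_\bi(y)$ does not involve $Z^j$. By \eqref{subword}, its other coefficients are exactly those of $\Delta_{\bi(j)}(y)$. This proves the last assertion. Since the crossings are normal, it also gives $\cO_\bi(y)|_{Z^j}\cong\cO_{\bi(j)}(y)$. For the other factor, two applications of Lemma~\ref{integral} give
$$\cO_\bi(\chi)|_{Z^j}\cong\bk_{v\chi}\otimes\cL_{\bi(j)}(\chi)\cong\bk_{v\chi-v'\chi}\otimes\cO_{\bi(j)}(\chi).\qedhere$$
\end{proof}

\section{Vanishing and recursive formulae}\label{recursions}

\emph{Fix $w$, $\mu$ and $\xi$ as in Section~\ref{chains}. Unless we say otherwise, all words and Weyl group elements have length at most $\ell(w)$.}

\subsection{}\label{generic} The segment $x(t)$ crosses one wall at a time.

\begin{lem}
Let $t\in[0,1]$. There is at most one positive real root $\beta$ with $x(t)(h_\beta)\in\bz$. If there is one, then $\mu(h_\beta)>0$ and $0<t<1$.
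\end{lem}

\begin{proof}
If $\mu(h_\beta)=0$ or $t\in\{0,1\}$, then $x(t)(h_\beta)\equiv\xi(h_\beta)$ modulo $\bz$, and this is not an integer by (a). Now suppose that $x(t)$ is integral on $h_\beta$ and $h_{\beta'}$, and put $h=\mu(h_{\beta'})h_\beta-\mu(h_\beta)h_{\beta'}$. Then $\mu(h)=0$, so $\xi(h)=x(t)(h)\in\bz$. By (a) we get $h=0$, and hence $\beta=\beta'$.
\end{proof}

\subsection{}\label{ends} We first consider the ends of the segment. If $\beta$ is an inversion of $w$, then $\xi(h_\beta)=(w\xi)(wh_\beta)$ lies in $(0,1)$ by (b) and (c). So for a reduced word $\bi$ of $w$ we have
\begin{equation}\label{top}
\cO_\bi(x(1))=\cO_\bi(\mu)\cong\bk_{w\mu}\otimes\cL_\bi(\mu).
\end{equation}

\begin{lem}
For any word $\bi$ we have $N^p_\bi(\xi)=0$ for $p>0$. The module $N_\bi(\xi)$ is $\bk_0$ if all coefficients of $\Delta_\bi(\xi)$ are positive, and is zero otherwise.
\end{lem}

\begin{proof}
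By (a) and (b), each coefficient is non--zero and has integer part $0$ or $-1$. Use induction on the length of $\bi$, applying Lemma~\ref{first} with $\chi=0$ or $\chi=-\omega_i$, and then \eqref{P1}.
\end{proof}

\subsection{}\label{vanish} Call $t\in[0,1]$ \emph{critical} for $\bi$ if some coefficient of $\Delta_\bi(x(t))$ is an integer. There are finitely many critical values, and they lie in $(0,1)$. For a reduced word they depend only on $v=w(\bi)$, and we then call them critical for $v$.

Let $\bi$ be reduced. The $\beta_j$ are distinct positive roots and $\mu$ is dominant. Hence $\fl{\Delta_\bi(x(t))}$ is a non--decreasing and right continuous function of $t$, which jumps only at the critical values. At a critical value $t$, Lemma~\ref{generic} shows that exactly one coefficient $x(t)(h_{\beta_j})$ is an integer, and that the jump is $Z^j$. Write $t^-$ for any sufficiently close number below $t$. Lemma~\ref{restrict} gives an exact sequence of equivariant sheaves
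\begin{equation}\label{wall}
0\to\cO_\bi(x(t^-))\to\cO_\bi(x(t))\to\bk_{vx(t)-vs_{\beta_j}x(t)}\otimes\cO_{\bi(j)}(x(t))\to0,
\end{equation}
whose last term is supported on $Z^j$. The same lemma shows that
\begin{equation}\label{noncrit}
\text{$t$ is not critical for $\bi(j)$.}
\end{equation}

\begin{prop}
Let $\bi$ be a word and let $t\in[0,1]$.
\begin{enumerate}[(i)]
\item If $\bi$ is reduced, then $N^p_\bi(x(t))=0$ for all $p>0$.
\item If $\bi$ is not reduced and $t$ is not critical for $\bi$, then $N^p_\bi(x(t))=0$ for all $p\ge0$.
\end{enumerate}
\end{prop}

\begin{proof}
We prove both parts together by induction on the length of $\bi$. The empty word is clear.

(i) The statement holds at $t=0$ by Lemma~\ref{ends}. By \eqref{noncrit} and the induction hypothesis, the last term of \eqref{wall} has no higher cohomology, whether or not $\bi(j)$ is reduced. So the statement persists across each critical value.

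(ii) Write $\bi=(i,\bi')$, $v'=w(\bi')$ and $x=x(t)$. The value $t$ is not critical for $\bi'$, and $a=(v'x)(h_i)$ is not an integer. By induction $\cO_{\bi'}(x)$ has no higher cohomology. By Lemma~\ref{first}, it suffices to show that
$$H_i^p\big(\bk_{-\chi}\otimes N_{\bi'}(x)\big)=0\quad\text{for all $p$, where }\chi(h_i)=\fl a .$$
If $\bi'$ is not reduced, then $N_{\bi'}(x)=0$ by induction.

If $\bi'$ is reduced, then $\ell(s_iv')<\ell(v')$, so $v'$ has a reduced word beginning with $i$. Applying Lemma~\ref{braid}, and then Lemma~\ref{first} to that word, we get
$$N_{\bi'}(x)\cong\bk_{s_i\chi'}\otimes E,\qquad \chi'(h_i)=\fl{(s_iv'x)(h_i)}=\fl{-a},$$
for some $\cP_i$--module $E$. Since $a\notin\bz$,
$$(\chi-s_i\chi')(h_i)=\fl a+\fl{-a}=-1,$$
and \eqref{P1} gives the required vanishing.
\end{proof}

\subsection{}\label{demazure} We can now pass from \eqref{KM} to arbitrary $\bk$. The first part of the next lemma is due to Kumar and Mathieu. We include the short deduction for completeness.

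\begin{lem}\mbox{}
\begin{enumerate}[(i)]
\item For all $\nu\in P^+$ and $u\in W$, of any length, and any reduced word $\bi$ for $u$, the bundle $\cL_\bi(\nu)$ has no higher cohomology and $H^0(Z_\bi,\cL_\bi(\nu))\cong V_u(\nu)^*$.
\item Let $0=M_0\subset\cdots\subset M_k=M$ be $\cB$--modules with $M_j/M_{j-1}\cong V_{u_j}(\nu_j)^*$. Then the $H_i(M_j)$ form a filtration of $H_i(M)$ with sections $V_{s_i*u_j}(\nu_j)^*$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Since $w$ and $\mu$ were arbitrary, the vanishing follows from \eqref{top} and Proposition~\ref{vanish}. Consequently $H^0(Z_\bi,\cL_\bi(\nu))$ is obtained by base change from the case $\bk=\bz$. Let $\epsilon$ be evaluation at $(\dot s_{i_1},\dots,\dot s_{i_n})$; this is a functional of weight $u\nu$. Over a field, the corresponding point of $Z_\bi$ has a dense $\cB$--orbit. So $\epsilon$ vanishes on no non--zero submodule of $H^0$, which means that $\epsilon$ generates the dual of $H^0$. As this holds modulo every prime, it holds over $\bz$. By \eqref{KM}, the dual over $\bz$ is therefore the lattice $\bu_\bz(\lie n^+)\epsilon$ in the complex Demazure module, and $\epsilon$ is an extremal vector.

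(ii) If $\ell(s_iu)>\ell(u)$, then (i) and \eqref{leray} give $H_i(V_u(\nu)^*)\cong V_{s_iu}(\nu)^*$ and $H_i^1(V_u(\nu)^*)=0$. If $\ell(s_iu)<\ell(u)$, then $V_u(\nu)^*\cong H_i(V_{s_iu}(\nu)^*)$ is a $\cP_i$--module, and \eqref{P1} applies. In both cases $H^1_i$ vanishes and $H_i$ gives $V_{s_i*u}(\nu)^*$. The long exact sequences finish the proof.
\end{proof}

\subsection{}\label{rec} For $v\in W$, $t\in[0,1]$ and $\eta\in P$, set
$$M(v,t,\eta)=\bk_{-\eta}\otimes N_v(x(t)).$$
These modules increase with $t$, and they change only at the critical values for $v$.

\begin{prop}\mbox{}
\begin{enumerate}[(i)]
\item Let $\beta$ be an inversion of $v$ with $x(t)(h_\beta)\in\bz$. If $\ell(vs_\beta)<\ell(v)-1$, then $M(v,t^-,\eta)=M(v,t,\eta)$. If $\ell(vs_\beta)=\ell(v)-1$, then $t$ is not critical for $vs_\beta$, and there is an exact sequence
$$0\to M(v,t^-,\eta)\to M(v,t,\eta)\to M(vs_\beta,t,\eta')\to0,$$
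where $\eta'\in P$ is defined by $\eta'-vs_\beta x(t)=\eta-vx(t)$.
\item If $\ell(s_iv)<\ell(v)$ and $(\eta-vx(t))(h_i)=0$, then
$$M(v,t,\eta)\cong H_i\big(M(s_iv,t,s_i\eta)\big).$$
\item The module $M(v,0,\eta)$ is $\bk_{-\eta}$ if $\xi(h_\beta)>0$ for all inversions $\beta$ of $v$, and is zero otherwise.
\end{enumerate}
\end{prop}

\begin{proof}
For (i), twist \eqref{wall} by $\bk_{-\eta}$ and take global sections. The result is exact by Proposition~\ref{vanish}(i). The word $\bi(j)$ is reduced precisely when $\ell(vs_\beta)=\ell(v)-1$. When it is not reduced, the last term vanishes by \eqref{noncrit} and Proposition~\ref{vanish}(ii).

For (ii), choose a reduced word for $v$ beginning with $i$. In Lemma~\ref{first} we have $a=(s_ivx(t))(h_i)=-\eta(h_i)$, so we may take $\chi=s_i\eta$. This gives the claim. Part (iii) is Lemma~\ref{ends}.
\end{proof}

\section{Proof of Theorems~\ref{thm1} and~\ref{thm2}}\label{proofs}

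\subsection{}\label{induction} We keep the notation of the previous section. Call a triple $(v,t,\eta)\in W\times(0,1]\times P$ \emph{good} if $\ell(v)\le\ell(w)$, the value $t$ is not critical for $v$, and $\eta-vx(t)$ is dominant.

\begin{prop}
Let $(v,t,\eta)$ be good, and let $C$ run over the chains starting at $(v,t,\eta)$. Then $\nu(C)\in P^+$, and $M(v,t,\eta)$ has a filtration with one section $V_{u(C)}(\nu(C))^*$ for each $C$.
\end{prop}

\begin{proof}
We use induction on $\ell(v)$; the argument includes the case $v=1$. For $0\le s\le t$ put
$$\pi(s)=\eta-vx(s)=\pi(t)+(t-s)\,v\mu .$$
The set of $s$ for which $\pi(s)$ is dominant is a closed interval $[t',t]$. If $\pi(s)(h_i)=0$ for some $s$, then $x(s)(v^{-1}h_i)\in\bz$. By Lemma~\ref{generic}, the affine function $\pi(\cdot)(h_i)$ is then not constant. It follows that
\begin{equation}\label{interior}
\pi(s)(h_i)>0\quad\text{for all $i\in I$ and all }t'<s<t .
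\end{equation}
By (C2), every chain starting at $(v,t,\eta)$ has $t_1\ge t'$, where $t_1=0$ if $r=0$. We show that the chains with $t_1>t'$ account for the quotient $M(v,t,\eta)/M(v,t',\eta)$, and that those with $t_1=t'$ account for the submodule $M(v,t',\eta)$.

\smallskip
\emph{The quotient.} Recall that $t$ is not critical for $v$. By Proposition~\ref{rec}(i), the quotient is filtered by the modules $M(vs_\beta,s,\eta')$, where
$$t'<s<t,\qquad x(s)(h_\beta)\in\bz,\qquad \ell(vs_\beta)=\ell(v)-1,\qquad \eta'-vs_\beta x(s)=\pi(s).$$
Each triple $(vs_\beta,s,\eta')$ is good, so the induction hypothesis applies to it. The chains with $t_1>t'$ are exactly those obtained by placing $(v,t,\eta)$ in front of a chain starting at one of these triples. This operation does not change $\nu(C)$. By \eqref{interior}, it does not change $u(C)$ either. So the quotient has the required filtration.

\smallskip
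\emph{The submodule, when $t'=0$.} Since $\pi(0)=\eta-v\xi$ is dominant, condition (b) gives
$$\eta(h_i)\ge\xi(v^{-1}h_i)>-1\quad\text{for all }i.$$
Hence $\eta\in P^+$. The only possible chain with $t_1=0$ consists of the single triple $(v,t,\eta)$, and it is a chain precisely when (C3) holds for $v$. By Proposition~\ref{rec}(iii), the module $M(v,0,\eta)$ is $\bk_{-\eta}=V_1(\eta)^*$ in that case, and is zero otherwise.

\smallskip
\emph{The submodule, when $t'>0$.} By the minimality of $t'$, there is $i\in I$ with
$$\pi(t')(h_i)=0,\qquad (v\mu)(h_i)<0 .$$
As $\mu$ is dominant, the root $\beta=-v^{-1}\alpha_i$ is positive. Thus $vs_\beta=s_iv$ has length $\ell(v)-1$. Moreover $x(t')(h_\beta)=-\eta(h_i)\in\bz$. So $t'$ is critical for $v$, and in particular $t'<t$. We also have
$$s_i\eta-s_ivx(t')=s_i\pi(t')=\pi(t').$$
By Proposition~\ref{rec}(i), the triple $(s_iv,t',s_i\eta)$ is good. By Lemma~\ref{generic}, it is the only possible second term of a chain with $t_1=t'$.

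The chains $C$ with $t_1=t'$ therefore correspond bijectively to the chains $C'$ starting at $(s_iv,t',s_i\eta)$. Under this correspondence
$$\nu(C)=\nu(C'),\qquad u(C)=s_i*u(C').$$
By induction, $M(s_iv,t',s_i\eta)$ is filtered by the modules $V_{u(C')}(\nu(C'))^*$. By Proposition~\ref{rec}(ii) and Lemma~\ref{demazure}(ii), the module $M(v,t',\eta)\cong H_i(M(s_iv,t',s_i\eta))$ is filtered by the modules $V_{u(C)}(\nu(C))^*$. This completes the induction.
\end{proof}

\subsection{Proof of Theorems~\ref{thm1} and~\ref{thm2}} The value $1$ is never critical, and
$$\lambda+w\mu-wx(1)=\lambda-w\xi$$
is dominant by (c). So the triple $(w,1,\lambda+w\mu)$ is good. By \eqref{top} and Lemma~\ref{demazure}(i),
$$M(w,1,\lambda+w\mu)\cong\bk_{-\lambda}\otimes V_w(\mu)^* .$$
The filtration given by Proposition~\ref{induction} has free sections. Its dual is the required Demazure flag of $\bk_\lambda\otimes V_w(\mu)$.\qed

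\subsection{Proof of Corollary~\ref{corsec}} Part (i) follows by applying Theorem~\ref{thm1} and Lemma~\ref{demazure}(ii) alternately.

For (ii), take $\lambda=k\sum_{i\notin J}\omega_i$, with $k$ so large that every weight of $\bk_\lambda\otimes V_w(\mu)$ is positive on $h_i$ for all $i\notin J$. Let $V_u(\nu)$ be a section of a Demazure flag of this module. Suppose that a reduced word for $u$ contains a letter $i\notin J$, and let $u'$ be the product of the final segment beginning with that letter. Then $u'\nu$ is a weight of $V_u(\nu)$ and $(u'\nu)(h_i)\le0$, which is a contradiction. Hence $u\in W_J$, and it remains to twist by $\bk_{-\lambda}$.\qed

\section{Proof of Theorem~\ref{thm3}}

We use the notation of Section~\ref{affine}.

\subsection{Proof of part (i)} Put $\lambda=(m-m')\omega_0\in P^+$ and $V=\bc_\lambda\otimes V_w(\mu)$, so that $\lambda+w\mu=[\gamma,m,0]$. The weight $\omega_0$ vanishes on $h_1,\dots,h_n,d$. So $V$ is a $\cP_i$--module for every $i\ne0$, and it is isomorphic to $D(m',\gamma)$ as a graded $\CG$--module. Theorem~\ref{thm2} gives a Demazure flag of $V$ by $\lie b$--submodules. We claim that this flag is automatically stable under $\cP_i$ for $i\ne0$.

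Let $0=M_0\subset\cdots\subset M_k=V^*$ be the dual filtration, with sections $V_{u_j}(\nu_j)^*$. Evaluation is an isomorphism of $\cP_i$--modules $H_i(V^*)\to V^*$. By naturality, it maps the $\cP_i$--submodule $H_i(M_j)$ into $M_j$. By Lemma~\ref{demazure}(ii),
$$\dim H_i(M_j)=\sum_{l\le j}\dim V_{s_i*u_l}(\nu_l)\ \ge\ \sum_{l\le j}\dim V_{u_l}(\nu_l)=\dim M_j .$$
So the image is all of $M_j$, and the claim follows. The flag therefore consists of graded $\CG$--submodules.

Consider a section, isomorphic to $V_u(\nu)$ as a $\lie b$--module. Its set of weights is stable under $s_i$ for $i\ne0$, and has $u\nu$ as its lowest element. Hence $(u\nu)(h_i)\le0$ for $i\ne0$. All weights of $V$ have level $m$ and non--negative grade. Thus $u\nu=[\gamma',m,p]$ for some $\gamma'$ and some $p\ge0$. By Section~\ref{functors}, the $\lie b$--isomorphism of the section with $V_u(\nu)$ commutes with $f_i$ for $i\neq0$. So the section is $\tau_p^*D(m,\gamma')$ as a graded $\CG$--module. The multiplicity formula now follows from Theorem~\ref{thm2}.\qed

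\subsection{Proof of part (ii)} Every $D(m,\gamma)$ is generated by its piece of grade zero, which is the irreducible $\mathring{\lie g}$--module of highest weight $\gamma$. So if $D(m',\gamma)$ has a level $m$ Demazure flag, the last section of the flag is $D(m,\gamma)$. In particular, the top grade of $D(m,\gamma)$ is at most that of $D(m',\gamma)$.

Write $[\gamma,m,0]=w\mu$ with $\mu\in P^+$. The top grade of $D(m,\gamma)$ is $\mu(d)$. The normalized invariant form of \cite[Chapter 6]{K90} is $W$--invariant, and this gives
$$\mu(d)=\frac{a_0}{2m}\big(|\gamma|^2-|\bar\mu|^2\big).$$
Here $a_0$ is the coefficient of $\alpha_0$ in the null root, and $\bar\mu$ is the restriction of $\mu$ to the Cartan subalgebra of $\mathring{\lie g}$. For a fixed level, $\bar\mu$ takes only finitely many values. Hence, if $m<m'$, the top grade of $D(m,\gamma)$ exceeds that of $D(m',\gamma)$ for all but finitely many $\gamma$.\qed

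\end{document}
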